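# Deterministic k-SUM in Small Space with Nearly Linear Savings in the Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exhaustive search solves $k$-SUM on $n$ numbers in $O(n^k)$ time. With linear space, the best published worst-case algorithms lower the exponent by about $\sqrt{2k}$ using randomization, and by about $\sqrt k$ without it. We lower it by $\Omega(k/\log k)$, deterministically, on both the word-RAM and the real-RAM. For all sufficiently large $k$ we show:

- $k$-SUM is in deterministic time $n^{k-\Omega(k/\log k)}$ and space $O(n)$. More generally, space $O(n^\delta)$ suffices for time $n^{k-\Omega(\delta k/\log k)}$, for every $\delta\in(0,1]$.
- Every product of $k$ sets of size $n$ in an abelian group can be partitioned into at most $n^{k/10}$ subproducts, each of which has either few distinct sums or no popular sum.
- When there is no popular sum, low-space collision search can be made deterministic after polynomial-time preprocessing, and it still gives a polynomial speedup.

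## 1 Introduction

In the $k$-SUM problem we are given $k$ lists of $n$ numbers, and must decide whether one number can be chosen from each list so that the total is zero. Exhaustive search takes $O(n^k)$ time and almost no space. Meet-in-the-middle roughly halves the exponent, but even the economical version of Schroeppel and Shamir [19] stores about $n^{k/4}$ numbers.

Say that an algorithm has *savings* $\sigma$ if it runs in $O(n^{k-\sigma})$ time. Large space gives savings linear in $k$. *How much of this survives when the space is no larger than the input?*

Lincoln, Vassilevska Williams, Wang and Williams [15] studied this question for deterministic algorithms, and obtained savings approaching $3$ in linear space. They asked whether the stronger randomized tradeoffs could be derandomized. Those tradeoffs come from the dissection technique of Dinur et al. [9], which was adapted to worst-case Subset Sum by Austrin et al. [2] and to $k$-SUM by Wang [23]. To our knowledge the best published bounds for large $k$ are those of Goldstein, Lewenstein and Porat [11]. In space $O(n^\delta)$, $\delta\le1$, they achieve savings of about $\delta\sqrt k$ deterministically, and match Wang's savings of about $\delta\sqrt{2k}$ with a Las Vegas algorithm.

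On random inputs one can do much better. Collision search gives savings linear in $k$ with very little space, as shown by Bansal, Garg, Nederlof and Vyas [4]. However, this method is randomized, and it breaks down when some partial sums have many representations, because it then keeps finding collisions among those representations.

### 1.1 Our Results

We overcome both difficulties at the price of a factor $O(\log k)$ in the savings.

**Theorem 1.** *There are absolute constants $c>0$ and $k_0$ such that for every $k\ge k_0$ and $\delta\in(0,1]$, $k$-SUM over the integers or the reals is solvable in deterministic time $O(n^{k-c\delta k/\log k})$ and space $O(n^\delta)$.*

Savings cannot exceed $k$. So in linear space, or in space $O(\sqrt n)$, Theorem 1 determines the best possible savings up to a factor $O(\log k)$. The result is asymptotic: our $c$ is tiny, and we claim no improvement for small $k$.

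The main ingredient is a structure theorem for sumsets. A *box* is a product $\mathcal B=B_1\times\dots\times B_m$ of finite sets, called its *sides*. It is *$d$-spread* if no value is the sum of more than a $1/d$ fraction of its tuples. Given an upper bound $n$ on the side sizes, it is *thin* if $|B_1+\dots+B_m|\le n^{4m/5}$.

**Theorem 2 (Partition Theorem).** *There is an absolute constant $c_1>0$ such that the following holds for every $m\ge2$ and all $n$ large enough in terms of $m$. In any abelian group, a box with $m$ sides of size at most $n$ can be partitioned into at most $n^{m/10}$ boxes, each of which is thin or $n^{c_1m/\log m}$-spread. For integers of $O(n^3)$ bits, the parts can be listed deterministically in time $n^{O(m)}$ and space $n^{O(1)}$.*

A partition is needed because a single box can have both a very popular sum and a very large sumset. For example, half of each side may be an interval and the other half generic.

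Thin boxes are easy to search, since we only need to try their distinct sums. Spread boxes are handled by the second ingredient.

**Theorem 3 (Deterministic Collision Search).** *Let $f:[P]\to\mathbb Z$ and $g:[Q]\to\mathbb Z$ have $\beta$-bit values, where $P,Q\le M$, and put $L=\beta+\log M$. Suppose both functions can be evaluated in time $L^{O(1)}$, and neither takes any value on more than a $1/d$ fraction of its inputs. After $(M\beta)^{O(1)}$ preprocessing time, we can decide for any given $s$ whether $f(x)+g(y)=s$ has a solution in time $PQ\,d^{-1/54}L^{O(1)}$. Both phases are deterministic and use space $L^{O(1)}$.*

The preprocessing in these two theorems is far slower than exhaustive search on the objects involved. We can afford it because we apply it to a small constant fraction of the lists, and reuse the outcome for every choice of elements from the other lists.

## 2 Preliminaries

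### 2.1 k-SUM

We write $A_1,\dots,A_k$ for the input lists. The variant that asks for $k$ distinct entries of one list reduces to $(\log n)^{O(k)}$ instances of ours. Indeed, the positions of a solution are distinct modulo some prime of size $O(k^2\log n)$, and we can try each such prime and each $k$-tuple of distinct residues.

Logarithms are in base 2. The parameters $k$, $m$ and $\delta$ are fixed, and $n$ is sufficiently large. Constant factors in time, space and bit length may depend on the fixed parameters. **Constants in exponents, as in $n^{O(1)}$ and $n^{O(m)}$, are absolute.**

### 2.2 Computational Model

We use the models of [15]. The input is read-only, and only working memory is counted. On the word-RAM each input integer fits in a word. The real-RAM has ordinary $O(\log n)$-bit words together with real registers, which can only be added and compared. We write $\mathsf{TISP}(T,S)$ for deterministic time $O(T)$ and simultaneous space $O(S)$, in both models.

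The following lemma lets us work with integers throughout. It is the method of Frank and Tardos [10]; Appendix A checks that it works in these models.

**Lemma 4.** *In $\mathsf{TISP}(n^{O(1)},n^{O(1)})$ we can replace the entries of a $k$-SUM instance by integers of $O(n^3)$ bits without changing which tuples are solutions.*

### 2.3 Entropy

All random variables take finitely many values. We write $\mathbf H$ for Shannon entropy, $\mathbf I$ for mutual information and $\mathrm{KL}$ for relative entropy. For independent $P,Q,R$ in an abelian group,

$$\mathbf H(P)\le \mathbf H(P+Q)\le \mathbf H(P)+\mathbf H(Q),\tag{1}$$

$$\mathbf H(P+Q+R)-\mathbf H(P+Q)\le \mathbf H(P+R)-\mathbf H(P).\tag{2}$$

Inequality (2) is due to Kaimanovich and Vershik [13]. It is the data processing inequality $\mathbf I(R;P+Q+R)\le\mathbf I(R;P+R)$.

**Definition 5.** A random variable $Y$ *$\varepsilon$-absorbs* a set $B$ if $\mathbf H(Y+X)\le\mathbf H(Y)+\varepsilon$ for every $B$-valued $X$ independent of $Y$.

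For example, a uniform element of a finite subgroup $0$-absorbs each coset of that subgroup. By (2), if $Y$ $\varepsilon$-absorbs $B$ then so does $U+Y$, for any independent $U$. Hence if $U,Y,X_1,\dots,X_t$ are independent and each $X_i$ lies in $B$, then

$$\mathbf H(U+Y+X_1+\dots+X_t)\le\mathbf H(U+Y)+\varepsilon t.\tag{3}$$

### 2.4 Other Prior Work

Alman and Vassilevska Williams [1] recently presented a truly subquadratic algorithm for 3-SUM, and Chan, Itakura, Ma and Yu [7] beat the exponent $\lceil k/2\rceil$ for every odd $k$. These results do not address large $k$ in linear space.

For Subset Sum, a very popular sum forces the whole set of subset sums to be small [3]. Bansal et al. [4] combined this fact with the collision search of Beame, Clifford and Machmouchi [5] to obtain a randomized polynomial-space algorithm. We follow the same win-win plan. The implication fails for $k$-SUM, and Theorem 2 takes its place. Amortizing expensive work on a few lists against the remaining lists also appears in [11].

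Our Absorption Lemma belongs to the Balog–Szemerédi–Gowers family, which has asymmetric [22], many-summand [6, 20] and entropic [21] versions. We need a version whose loss per summand does not grow with the number of summands. The idea of minimizing an entropy functional and comparing the minimizer with sums of its own copies is borrowed from Gowers, Green, Manners and Tao [12].

The walks in Theorem 3 use distinguished points [18]. Building such walks from levels of hash functions with bounded independence is due to Chen, Jin, Williams and Wu [8]; see also Lyu and Zhu [16]. Their algorithms are randomized. We fix the randomness one level at a time, in the manner of Nisan [17].

## 3 Building Blocks

This section develops two tools for the Partition Theorem. The first turns a popular sum into large subsets of the sides that are absorbed by a common variable of small entropy. The second measures the progress made by passing to these subsets. We begin with the reason absorption is useful.

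**Lemma 6.** *If $U$ $\lambda$-absorbs each of the nonempty sets $B_1,\dots,B_r$, and all $|B_i|\le n$, then*
$$2\log|B_1+\dots+B_r|\le\mathbf H(U)+r(\lambda+\log n).$$

*Proof.* Choose one representing tuple for each element of the sumset. Let $Z=(Z_1,\dots,Z_r)$ be uniform on these tuples and independent of $U$. Put $S_i=U+Z_1+\dots+Z_i$. Since $\mathbf H(S_i\mid Z_i)\le\mathbf H(S_{i-1})$,

$$\begin{aligned}\mathbf H(S_i)-\mathbf H(S_{i-1})&\le\mathbf I(Z_i;S_i)\le\mathbf I(Z_i;\,Z_{<i},\,U+Z_i)\\&=\mathbf I(Z_i;Z_{<i})+\mathbf H(U+Z_i\mid Z_{<i})-\mathbf H(U)\\&\le\log n-\mathbf H(Z_i\mid Z_{<i})+\lambda.\end{aligned}$$

Summing gives $\mathbf H(S_r)+\mathbf H(Z)\le\mathbf H(U)+r(\lambda+\log n)$. Finally, $\mathbf H(S_r)\ge\mathbf H(\sum_i Z_i)=\mathbf H(Z)=\log|B_1+\dots+B_r|$. ∎

### 3.1 Absorption Lemma

**Lemma 7 (Absorption Lemma).** *Let $m\ge2$, let $\theta\ge\log m$ be an integer, and put $\varepsilon=2500\,\theta$. Suppose the box $\mathcal B=B_1\times\dots\times B_m$ is not $2^{\theta m}$-spread. Then there are a set $I\subseteq[m]$ with $|I|\ge3m/4$, subsets $B_i'\subseteq B_i$ for $i\in I$, and a random variable $Y^*$ with $\mathbf H(Y^*)\le\varepsilon m$, such that for every $i\in I$,*
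$$|B_i'|\ge2^{-\varepsilon}|B_i|\qquad\text{and}\qquad Y^*\ \varepsilon\text{-absorbs }B_i'.$$
*If each side consists of at most $n$ integers of $O(n^3)$ bits, then such $I$ and $B_i'$ can be found in $\mathsf{TISP}(n^{O(m)},n^{O(1)})$.*

*Proof.* For a nonempty $I_0\subseteq[m]$, a *pair over $I_0$* is a jointly distributed $(Y,X)$ of the following form. The variable $Y$ is a group element. The variable $X=(J,b)$ consists of an index $J$, uniform on $I_0$ and independent of $Y$, and an element $b\in B_J$. Inside a sum, $X$ stands for $b$.

The entropy of $X$ is at most $h=\log|I_0|+\mathbb E\log|B_J|$. Define the nonnegative quantities

$$\gamma=h-\mathbf H(X\mid Y),\qquad\alpha=h-\mathbf H(X\mid Y+X),\qquad\tau=\alpha+2\gamma+\mathbf H(Y)/m.$$

Since $(Y,X)$ and $(Y+X,X)$ determine each other,

$$\mathbf H(Y+X)-\mathbf H(Y)=\alpha-\gamma.\tag{4}$$

**Step 1: a pair with $\tau\le34\theta$.** Let $s$ be the sum of more than a $2^{-\theta m}$ fraction of the tuples, and let $Z$ be uniform on those tuples. Then $\log|\mathcal B|-\mathbf H(Z)\le\theta m$. For $S\subseteq[m]$, the partial sum $Y_S=\sum_{i\in S}Z_i$ is determined both by $Z_S$ and by $Z_{[m]\setminus S}$. Therefore
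$$\mathbf H(Y_S)\le\mathbf I(Z_S;Z_{[m]\setminus S})\le\theta m.$$

To a proper subset $S$ associate the pair $(Y_S,(J,Z_J))$ over $I_0=[m]\setminus S$, with $J$ independent of $Z$. It satisfies

$$\gamma\le\mathbb E_{j\in I_0}\big[\log|B_j|-\mathbf H(Z_j\mid Z_S)\big],\qquad \alpha-\gamma\le\log m+\mathbb E_{j\in I_0}\big[\mathbf H(Y_{S\cup\{j\}})-\mathbf H(Y_S)\big].$$

Let $S$ consist of the first $t$ indices in a random ordering of $[m]$, where $t$ is uniform in $\{0,\dots,\lceil m/8\rceil-1\}$. We may take $j$ to be the next index in the ordering.

Along any ordering, the terms in the first bracket are nonnegative and have total at most $\theta m$, by the chain rule. The terms in the second bracket telescope to at most $\theta m$. So on average $\gamma\le8\theta$ and $\alpha-\gamma\le9\theta$. Since $\tau=(\alpha-\gamma)+3\gamma+\mathbf H(Y_S)/m$, some $S$ gives $\tau\le34\theta$. Fix this $S$, and note that $|I_0|>7m/8$.

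**Step 2: a pair that smoothing cannot improve.** Given a pair $(Y,X)$, let $X_1,X_2,\dots$ be conditionally independent copies of $X$ given $Y$, and put $S_t=Y+X_1+\dots+X_t$. Call $(S_t,X_{t+1})$ the *$t$-smoothing* of $(Y,X)$. It is again a pair over $I_0$, because the index of $X_{t+1}$ is uniform given $Y,X_1,\dots,X_t$.

Consider all finite sequences of smoothings, of positive lengths $t_1,\dots,t_r$, applied to the pair from Step 1. Choose a sequence that minimizes
$$\tau+\theta\,(t_1+\dots+t_r)/m.$$
The empty sequence has value at most $34\theta$, and $\tau\ge0$. So a minimizer exists, and it has $\sum t_j\le34m$ and $\tau\le34\theta$. From now on $(Y,X)$ is the resulting pair.

Let $\alpha_t,\gamma_t$ be the parameters of its $t$-smoothing, so that $\alpha_0,\gamma_0$ are its own. For $t\ge1$ put
$$D_t=\mathbf H(S_t)-\mathbf H(Y),\qquad e_t=D_t/t-D_1.$$
By (4), $D_1=\alpha_0-\gamma_0\le34\theta$ and $D_{t+1}-D_t=\alpha_t-\gamma_t$. Minimality gives

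$$2(\gamma_0-\gamma_t)\le\alpha_t-\alpha_0+(D_t+\theta t)/m.\tag{5}$$

The joint entropy of $X_1,\dots,X_{t+1},S_{t+1}$ equals that of $X_1,\dots,X_{t+1},Y$, which is $\mathbf H(Y)+(t+1)(h-\gamma_0)$. By subadditivity and symmetry it is at most $\mathbf H(S_{t+1})+(t+1)(h-\alpha_t)$. Thus $\alpha_t\le\gamma_0+D_{t+1}/(t+1)$, that is,

$$\alpha_t-\alpha_0\le e_{t+1}.\tag{6}$$

Combining (5) and (6),
$$(t+1)e_{t+1}-te_t=(\alpha_t-\alpha_0)+(\gamma_0-\gamma_t)\le\tfrac32e_{t+1}+\frac{t(D_1+e_t+\theta)}{2m}.$$

Let $t^*=\lceil m/2\rceil$. We claim that $e_t\le70\theta(t-1)/m$ for $1\le t\le t^*$. We have $e_1=0$. If the claim holds for some $t<t^*$, then $e_t\le35\theta$, and the last display gives
$$(t-\tfrac12)\,e_{t+1}\le t\Big(\frac{70\theta(t-1)}m+\frac{35\theta}m\Big)=(t-\tfrac12)\,\frac{70\theta t}m.$$
This proves the claim. Using $\mathbf H(Y)\le34\theta m$ and $\gamma_0\le17\theta$, we conclude that

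$$\frac{\mathbf H(S_{t^*})}{t^*}+\gamma_0=\frac{\mathbf H(Y)}{t^*}+D_1+e_{t^*}+\gamma_0\le(68+34+35+17)\theta=154\theta.\tag{7}$$

**Step 3: extracting the subsets.** For a value $y$ of $Y$, let $\mu$ be the law of $X$ given $Y=y$, and let $V_t$ be a sum of $t$ independent samples from $\mu$. Averaged over $y$, the entropy $\mathbf H(V_{t^*})$ equals $\mathbf H(S_{t^*}\mid Y)\le\mathbf H(S_{t^*})$, and $h-\mathbf H(\mu)$ equals $\gamma_0$. By (7) we can fix $y$ with

$$\mathbf H(V_{t^*})/t^*+h-\mathbf H(\mu)\le154\theta.\tag{8}$$

Under $\mu$ the index is uniform on $I_0$. Writing $\mu_i$ for the law of $b$ given index $i$, we have $h-\mathbf H(\mu)=\mathbb E_{i\in I_0}[\log|B_i|-\mathbf H(\mu_i)]\ge0$.

Set $Y^*=V_{t^*-1}$, so that $\mathbf H(Y^*)\le154\theta m$. For a group element $b$, let $\kappa(b)=\mathrm{KL}(Y^*+b\,\|\,V_{t^*})\ge0$. By (2) the increments of $\mathbf H(V_t)$ are nonincreasing, so
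$$\mathbb E_\mu\,\kappa=\mathbf H(V_{t^*})-\mathbf H(V_{t^*-1})\le\mathbf H(V_{t^*})/t^*.$$

By (8) and Markov's inequality, at least $\frac78|I_0|>\frac34m$ indices $i$ satisfy
$$\mathbb E_{\mu_i}\kappa+\log|B_i|-\mathbf H(\mu_i)\le1232\theta.$$
Let $I$ be the set of these indices, and let $B_i'=\{b\in B_i:\kappa(b)\le2464\theta\}$. For $i\in I$ we have $\mu_i(B_i')\ge1/2$, and therefore
$$\mathbf H(\mu_i)\le1+\log|B_i|-\tfrac12\log(|B_i|/|B_i'|).$$
It follows that $\log(|B_i|/|B_i'|)\le2464\theta+2\le\varepsilon$.

If $X'$ lies in $B_i'$ and is independent of $Y^*$, then

$$\mathbf H(Y^*+X')-\mathbf H(Y^*)=\mathbb E\,\kappa(X')-\mathrm{KL}(Y^*+X'\,\|\,V_{t^*})\le\max_{b\in B_i'}\kappa(b).\tag{9}$$

So $Y^*$ $\varepsilon$-absorbs $B_i'$.

**Step 4: finding the subsets.** The law $\mu$ is specified by $s$, the set $S$, the sequence $(t_j)$ of total at most $34m$, and the value $y$. The last is a sum of at most $35m$ elements of the sides. So there are $n^{O(m)}$ candidates, and we try them all.

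Let $p_j(y,x)$ be the joint law after $j$ smoothings, and let $p_j(y)=\sum_xp_j(y,x)$. The vector $p_0(y,\cdot)$ has at most $mn$ entries and is computed by scanning $\mathcal B$. With $t=t_{j+1}$,
$$p_{j+1}(y',x)=\sum_{x_1,\dots,x_t}p_j(y,x)\prod_{l=1}^t\frac{p_j(y,x_l)}{p_j(y)},\qquad\text{where }y=y'-x_1-\dots-x_t,$$
and terms with $p_j(y)=0$ are omitted. Computing one vector at stage $j+1$ thus takes at most $(mn)^t$ recursive calls, each returning one vector at stage $j$. Hence $\mu$ is computed in time $n^{O(m)}$ and space $n^{O(1)}$. Given $\mu$, nested loops over tuples of samples compute $\mathbf H(Y^*)$ and every $\kappa(b)$ within the same bounds.

All these probabilities are built from nonnegative integers by sums of $n^{O(m)}$ terms, products of $O(m)$ terms and quotients, nested to depth $O(m)$. There is no cancellation. So $n$-bit floating-point arithmetic detects zeros exactly, and gives $\mathbf H(Y^*)$ and each finite $\kappa(b)$ to within $1$.

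For each candidate, let $B_i'$ contain the elements of $B_i$ whose computed $\kappa$ is at most $\varepsilon-1$, and let $I=\{i:|B_i'|\ge2^{-\varepsilon}|B_i|\}$. Accept if $|I|\ge3m/4$ and the computed $\mathbf H(Y^*)$ is at most $\varepsilon m-1$. Every accepted candidate is valid by (9), and the candidate from Steps 1–3 is accepted. ∎

### 3.2 Halving Lemma

For subspaces $V$ and $Y$ of a vector space, $\dim(V\cap Y)+\dim((V+Y)/Y)=\dim V$. So either intersecting with $Y$ or working modulo $Y$ halves the dimension of $V$. We need a version of this for arbitrary sets.

For a set $B$, a random variable $U$ and $\lambda>0$, define
$$\rho_\lambda(B\mid U)=\sup\big\{\mathbf H(U+X_1+\dots+X_t)-\mathbf H(U)-\lambda t\big\}.$$
The supremum is over all $t\ge0$ and all $B$-valued $X_1,\dots,X_t$ that are independent of each other and of $U$. It plays the role of the dimension of $B$ modulo $U$.

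Fix $\varepsilon$ and $m$. For $r\ge1$, say that $B$ *has level $r$ over $U$* if
$$\rho_{r\varepsilon}(B\mid U)\le\varepsilon m/2^{r-1}.$$
Every set has level $0$. Having level $r$ is preserved when $B$ is replaced by a subset. By (2), it is also preserved when an independent variable is added to $U$.

**Lemma 8 (Halving Lemma).** *Suppose $B$ has level $r$ over $U$. Let $Y$ be independent of $U$, with $\mathbf H(Y)\le\varepsilon m$, and suppose $Y$ $\varepsilon$-absorbs $B'\subseteq B$. Then $B'$ has level $r+1$ over $U$, or $B$ has level $r+1$ over $U+Y$.*

*Proof.* Let $V$ be a sum of $t$ variables in $B$, and $V'$ a sum of $t'$ variables in $B'$. All these variables are independent of each other and of $U$ and $Y$.

By (1) and (3), $\mathbf H(U+V')\le\mathbf H(U+Y+V')\le\mathbf H(U)+\varepsilon m+\varepsilon t'$. So $B'$ has level $1$ over $U$, which settles the case $r=0$.

For $r\ge1$, put $\lambda=r\varepsilon$. Applying (1), then (2), then the definition of $\rho$ together with (3),
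$$\begin{aligned}\mathbf H(U+Y+V)+\mathbf H(U+V')&\le\mathbf H(U+V'+Y+V)+\mathbf H(U+V')\\&\le\mathbf H(U+V'+V)+\mathbf H(U+V'+Y)\\&\le\mathbf H(U)+\rho_\lambda(B\mid U)+\lambda(t+t')+\mathbf H(U+Y)+\varepsilon t'.\end{aligned}$$
Rearranging and taking suprema over $V$ and $V'$ gives
$$\rho_\lambda(B\mid U+Y)+\rho_{\lambda+\varepsilon}(B'\mid U)\le\rho_\lambda(B\mid U).$$
One of the two terms on the left is at most $\varepsilon m/2^r$. Since $\rho_{\lambda+\varepsilon}\le\rho_\lambda$, the lemma follows. ∎

## 4 Every Box Splits into Thin and Spread Boxes

We now prove Theorem 2. We first define a measure of progress, and then give an algorithm that makes progress without ever computing this measure. Set
$$R=\lceil\log m\rceil+1,\qquad\theta=\Big\lfloor\frac{\log n}{150000\,R}\Big\rfloor,\qquad\varepsilon=2500\,\theta\le\frac{\log n}{60R}.$$
For large $n$ we have $\theta\ge\log m$ and $2^{\theta m}=n^{\Omega(m/\log m)}$. Call a box *finished* if it is thin or $2^{\theta m}$-spread.

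### 4.1 The Rank of a Box

A box has *rank at most $q$* if there are a random variable $U$ and integers $r_1,\dots,r_m\in\{0,\dots,R\}$ such that side $i$ has level $r_i$ over $U$, and
$$\sum_i(R-r_i)\le q,\qquad\mathbf H(U)\le4\varepsilon\sum_ir_i.$$
Taking $U=0$ and all $r_i=0$ shows that every box has rank at most $mR$. A bound on the rank is inherited by sub-boxes. We write $\mathcal B[i\leftarrow B']$ for $\mathcal B$ with side $i$ replaced by $B'$.

**Lemma 9.** *Let $\mathcal B$ be an unfinished box of rank at most $q$, with sides of size at most $n$. Let $I$ and $(B_i')_{i\in I}$ satisfy the conclusion of Lemma 7. Then $q\ge1$, and $\mathcal B[i\leftarrow B_i']$ has rank at most $q-1$ for some $i\in I$.*

*Proof.* Let $U$ and $(r_i)$ witness the rank. A side of level $R$ has $\rho_{R\varepsilon}\le\varepsilon$, so $U$ $(R+1)\varepsilon$-absorbs it.

Suppose $r\ge m/2$ of the indices have $r_i=R$. Apply Lemma 6 to these sides, and bound the size of each other side by $n$. Since $\mathbf H(U)\le4\varepsilon mR$,
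$$\log|B_1+\dots+B_m|\le\Big(m-\frac r2\Big)\log n+2\varepsilon mR+\frac{(R+1)\varepsilon m}2\le\frac34m\log n+3\varepsilon mR\le\frac45m\log n.$$
Then $\mathcal B$ is thin, a contradiction. So more than $m/2$ indices have $r_i<R$. In particular $q\ge1$, and the set $I'=\{i\in I:r_i<R\}$ has at least $m/4$ elements.

Apply Lemma 8 to each $i\in I'$, with $Y=Y^*$ taken independent of $U$. If some $B_i'$ has level $r_i+1$ over $U$, then that $i$ is as required.

Otherwise, $B_i$ has level $r_i+1$ over $U+Y^*$ for every $i\in I'$. Replace $U$ by $U+Y^*$ and increment $r_i$ for all $i\in I'$. The other sides keep their levels, and the entropy grows by at most $\varepsilon m\le4\varepsilon|I'|$. So $\mathcal B$ itself has rank at most $q-1$, and every $i\in I$ is as required. ∎

### 4.2 The Partition Algorithm

*Proof of Theorem 2.* We run the following procedure with $q=mR$. A *dry run* is a call whose output is discarded.

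```
Algorithm 1: Split(B, q)
  while B is nonempty and unfinished:
      if q = 0: return failure
      compute I and the sets B'_i by Lemma 7
      find i in I for which a dry run of Split(B[i <- B'_i], q-1) succeeds
      if there is no such i: return failure
      run Split(B[i <- B'_i], q-1) again, keeping its output
      B := B[i <- B_i \ B'_i]
  if B is nonempty: output B
  return success
```

By induction on $q$, a successful call outputs a partition of its box into finished boxes.

Also by induction on $q$, a call on a box of rank at most $q$ succeeds. The current box is always a sub-box of the original one, so its rank stays at most $q$ whichever indices were chosen earlier. In every iteration, Lemma 9 therefore supplies an index whose dry run succeeds.

Next we count. In any call, successful or not, each completed iteration multiplies $|\mathcal B|$ by at most $1-2^{-\varepsilon}$. So a call has at most $\Lambda=2^\varepsilon m\ln n+1$ iterations. The number of boxes output is at most
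$$(\Lambda+1)^{mR}\le2^{\varepsilon mR}\,n^{o(1)}\le n^{m/60+o(1)}\le n^{m/10}.$$
This proves the existence statement in every abelian group.

Each iteration makes at most $m+1$ recursive calls, so the total number of calls is also at most $n^{m/60+o(1)}$. A double loop over the tuples tests whether a box is finished: it counts the representations of each sum, and it counts the tuples that are lexicographically first for their sum. Together with Lemma 7, this gives time $n^{O(m)}$. The recursion has depth at most $mR$ and each call stores $O(m)$ subsets of the sides, so the space is $n^{O(1)}$. ∎

## 5 Spread Boxes Can Be Searched Deterministically

This section proves Theorem 3. We describe a randomized trial built from $O(\log d)$ hash functions, each with constant independence. Every additional function multiplies the success probability by more than it multiplies the cost. We then remove the randomness one function at a time.

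We may assume that $d\ge2$ and that $M$ is a power of two. Call $s$ *attainable* if $s=f(x)+g(y)$ for some $x,y$. There are at most $M^2$ attainable targets. Fix the constants
$$W=2^{11},\qquad T=3W,\qquad K=2^{54}\ge10T^4.$$

### 5.1 Walks and Trials

Let $V=\{0,\dots,2M-1\}$ be the set of *vertices*. Number the inputs of $f$ and $g$ from zero, and define
$$F_s(u)=\begin{cases}f(u\bmod P)&\text{if }u<M,\\ s-g((u-M)\bmod Q)&\text{if }u\ge M.\end{cases}$$
A *claw* is a pair $(u,u')$ with $u<M\le u'$ and $F_s(u)=F_s(u')$. A claw exists exactly when $s$ is attainable.

Each input of $f$ corresponds to between $M/(2P)$ and $2M/P$ vertices, and similarly for $g$. So $F_s$ takes no value on more than a $2/d$ fraction of $V$. If $s$ is attainable, a uniform pair of vertices is a claw with probability at least $1/(16PQ)$.

Over all attainable $s$, there are $O(M^4)$ nonzero differences $F_s(u)-F_s(u')$, each with $O(\beta)$ prime factors. By exhaustive search we find a prime $p\le(M\beta)^{O(1)}$ that divides none of them.

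Take the smallest binary field with at least $\max(p,2MW)$ elements. Each polynomial of degree less than $4T$ over this field defines a hash function: evaluate it at $v\bmod p$ and truncate the result, to obtain
$$h(v)=(\mathrm{next}(v),\mathrm{flag}(v))\in V\times\{0,\dots,W-1\}.$$
This family $\mathcal H$ has size $(M\beta)^{O(1)}$. For every attainable $s$, it is $4T$-wise independent on the values of $F_s$.

Given $s$ and $h_1,h_2,\dots\in\mathcal H$, we define maps $r_i$ from $V$ to the values of $F_s$. Let $r_0=F_s$. To define $r_{i+1}(u)$, follow a *walk* that starts at $u$ and uses $h_{i+1}$. At each vertex $z$, compute its *value* $v=r_i(z)$. Stop if $\mathrm{flag}(v)=0$ or if $z$ is the $T$-th vertex of the walk. Otherwise move to $\mathrm{next}(v)$. The last value seen is $r_{i+1}(u)$.

```
Algorithm 2: Find_i(u, u')
  if i = 0: succeed if (u, u') is a claw, and fail otherwise
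  compute the two walks that define r_i(u) and r_i(u')
  if they end in different values: fail
  let (a, a') be the lexicographically first pair of positions
      at which the two walks have equal values
  return Find_{i-1}(vertex a of the first walk, vertex a' of the second)
```

One call of $\mathrm{Find}_i$ costs $T^iL^{O(1)}$ time and $(i+1)L^{O(1)}$ space. If it succeeds, then $r_i(u)=r_i(u')$ and $s$ is attainable.

For independent uniform $u,u'$, let $\chi_i=\Pr[r_i(u)=r_i(u')]$, and define
$$w_i=\begin{cases}\Pr[\mathrm{Find}_i(u,u')\text{ succeeds}]&\text{if }\chi_i\le2K^i/d,\\0&\text{otherwise.}\end{cases}$$
Both quantities depend on $s$ and $h_1,\dots,h_i$. For attainable $s$ we have $w_0\ge1/(16PQ)$. Let $\ell=\lfloor\log_K(d/2)\rfloor$.

**Lemma 10.** *Fix an attainable $s$, an index $i<\ell$, and any $h_1,\dots,h_i$. For uniform $h_{i+1}\in\mathcal H$,*
$$\mathbb E\,w_{i+1}\ge\frac{W^2}{128}\,w_i.$$

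*Proof.* Assume $w_i>0$, and write $\chi=\chi_i\le2K^i/d\le1/K$. A uniform vertex has any given $r_i$-value with probability at most $\sqrt\chi$.

Let $u,u',z,z'$ be independent uniform vertices. Let $E$ be the event that $\mathrm{Find}_{i+1}(u,u')$ succeeds, and $C$ the event that $r_{i+1}(z)=r_{i+1}(z')$. The indicator of $\chi_{i+1}\le K\chi$ is at least $1-\chi_{i+1}/(K\chi)$, so

$$\mathbb E\,w_{i+1}\ge\Pr[E]-\frac{\Pr[E\cap C]}{K\chi}.\tag{10}$$

The four walks query $h_{i+1}$ at no more than $4T$ points. So we may treat it as a fully random function whose flags and pointers are revealed when first used. Give each walk its own supply of $T$ independent uniform vertices and $T$ independent uniform flags. The walk starts at the first of these vertices, and takes unrevealed pointers and flags from its supply in order.

*Lower bound on $\Pr[E]$.* Let $u_1,u_2,\dots$ and $u_1',u_2',\dots$ be the vertex supplies of the first two walks. For $a,a'\in[W]$, let $E_{a,a'}$ be the event that all of the following hold.

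1. $\mathrm{Find}_i(u_a,u'_{a'})$ succeeds.
2. The vertices $u_1,\dots,u_{2W},u_1',\dots,u'_{a'-1}$ have distinct values.
3. In the first supply, the first $W$ flags are nonzero and at least one of the next $W$ is zero. In the second supply, the first $a'-1$ flags are nonzero.

Condition 1 has probability $w_i$. Given $u_a$ and $u'_{a'}$, condition 2 fails with probability at most $T^2\sqrt\chi/2\le1/2$. Condition 3 is independent of both, and has probability at least $(1-1/W)^{2W}\big(1-(1-1/W)^W\big)\ge1/32$. So $\Pr[E_{a,a'}]\ge w_i/64$.

On $E_{a,a'}$, the first walk is $u_1,\dots,u_e$ for some $e$ with $W<e\le2W$. The second is $u_1',\dots,u'_{a'},u_{a+1},\dots,u_e$, which has fewer than $T$ vertices. The walks end in the same value, and their first pair of equal values is at $(a,a')$. Hence the events $E_{a,a'}$ are disjoint and each implies $E$. This gives $\Pr[E]\ge W^2w_i/64$.

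*Upper bound on $\Pr[C\mid E]$.* Condition on everything revealed by the first two walks, which determines $E$. Let $O$ be the set of their values, so $|O|\le2T$. Let $N$ and $N'$ be the sets of values of the vertices in the third and fourth supplies.

Suppose $N\cap N'=\emptyset$. If $N$ misses $O$, then the values of the third walk stay in $N$, and those of the fourth stay in $N'\cup O$. If $N'$ misses $O$, they stay in $N\cup O$ and $N'$ respectively. In both cases $C$ fails.

So $C$ requires that $N$ meets $N'$, or that both sets meet $O$. Since $N$ and $N'$ are independent,
$$\Pr[C\mid E]\le T^2\chi+(2T^2\sqrt\chi)^2\le5T^4\chi\le K\chi/2.$$
By (10), $\mathbb E\,w_{i+1}\ge\Pr[E]/2\ge W^2w_i/128$. ∎

### 5.2 Removing the Randomness

We use a standard fact. A sequence of $N$ pairwise independent uniform $b$-bit strings can be generated from a seed of $O(b+\log N)$ bits, with any one string computable in time polynomial in the seed length.

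*Proof of Theorem 3.* Put $N=64M^4$ and $\omega_i=(W^2/256)^i/(16PQ)$. For $i=0,\dots,\ell$ we construct an implicit list $\Omega_i$ of $N$ sequences $(h_1,\dots,h_i)$ such that

$$\text{for every attainable }s,\text{ the average of }w_i\text{ over }\Omega_i\text{ is at least }\omega_i.\tag{11}$$

The list $\Omega_0$ consists of $N$ empty sequences. Given $\Omega_i$, draw $N$ pairwise independent uniform samples $(j,h)\in[N]\times\mathcal H$. Each sample stands for the $j$-th sequence of $\Omega_i$ extended by $h$.

Fix an attainable $s$. By Lemma 10, the quantity $w_{i+1}\in[0,1]$ of one sample has mean $\nu\ge2\omega_{i+1}\ge1/(8M^2)$. By Chebyshev's inequality, the sample average is below $\nu/2$ with probability at most $4/(N\nu)\le1/(2M^2)$. A union bound over the attainable targets shows that some seed gives a list $\Omega_{i+1}$ satisfying (11).

The seed has $O(\log(M\beta))$ bits, so we can try every seed. We check (11) exactly, by looping over all pairs $(x,y)$, all list entries and all pairs of vertices. A list entry is recovered by following indices back through the stored seeds. Since $T^\ell\le d\le M$, the whole construction takes time $(M\beta)^{O(1)}$ and space $L^{O(1)}$.

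A *trial* consists of an entry of $\Omega_\ell$ and a pair of vertices, on which we run $\mathrm{Find}_\ell$. By (11), a uniform trial succeeds for any given attainable target with probability at least $\omega_\ell$. In particular $\omega_\ell\le1$. By Chebyshev's inequality, a *batch* of $\lceil2/\omega_\ell\rceil$ pairwise independent trials contains a success with probability at least $1/2$.

So for any set of pairs $(x,y)$, some batch succeeds on the target $f(x)+g(y)$ for at least half of them. A batch also has a seed of $O(\log(M\beta))$ bits. By exhaustive search we greedily choose $O(\log M)$ batches that together succeed on every attainable target. To tell whether a pair is still uncovered, we rerun the batches already chosen. This completes the preprocessing, and we keep only $p$ and the seeds.

On a query $s$, run every trial of the chosen batches, and accept if one succeeds. Attainable targets are accepted by construction. Other targets are rejected because they have no claw. The time is
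$$\frac{T^\ell}{\omega_\ell}\,L^{O(1)}=PQ\Big(\frac{768}W\Big)^\ell L^{O(1)}\le PQ\,2^{-\ell}L^{O(1)}\le PQ\,d^{-1/54}L^{O(1)}.\qquad∎$$

## 6 k-SUM

### 6.1 An Algorithm in Fixed Polynomial Space

We first combine Theorems 2 and 3 into an algorithm whose space exponent does not depend on $k$.

**Theorem 11.** *There are absolute constants $c_2>0$, $C\ge1$ and $k_0$ such that for every $k\ge k_0$, $k$-SUM is in $\mathsf{TISP}(n^{k-c_2k/\log k},n^C)$.*

*Proof.* Apply Lemma 4 and remove duplicates within each list. Let $m=\lfloor\eta k\rfloor$ for a small absolute constant $\eta>0$, and let $d=n^{c_1m/\log m}$. Theorem 2 gives a partition $\mathcal P$ of $A_1\times\dots\times A_m$ and a partition $\mathcal Q$ of $A_{m+1}\times\dots\times A_{2m}$. We generate their parts one at a time, restarting the generator when needed.

```
Algorithm 3: k-SUM
  for each thin box in either partition:
      for each distinct sum v of that box:
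          for each tuple from the other k-m lists:
              if its sum is -v: return true
  for each d-spread box B of the first partition:
      for each d-spread box B' of the second partition:
          preprocess the sum maps of B and B' by Theorem 3
          for each tuple from the last k-2m lists, with sum v:
              if the query s = -v is accepted: return true
  return false
```

The distinct sums of a box are listed by scanning its tuples and keeping those that are lexicographically first for their sum.

The algorithm returns true only if a solution exists. Conversely, the first $m$ entries of a solution lie in a part of $\mathcal P$, and the next $m$ lie in a part of $\mathcal Q$. If either part is thin, the first phase returns true. Otherwise both parts are $d$-spread, and the second phase does.

Theorem 3 is used with $M=n^m$ and $\beta=O(n^3)$, so all steps use space $n^{O(1)}$. The running time has three contributions.

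- Generating and classifying boxes, listing distinct sums and preprocessing take $n^{O(m)}$ time in total. This is $O(n^{k/2})$ if $\eta$ is small enough.
- The innermost loop of the first phase takes total time at most $n^{m/10}\cdot n^{4m/5}\cdot n^{k-m+O(1)}=n^{k-m/10+O(1)}$.
- Since $\mathcal P$ and $\mathcal Q$ are partitions, the queries take total time at most
$$n^{k-2m+O(1)}\sum_{\mathcal B\in\mathcal P}\sum_{\mathcal B'\in\mathcal Q}|\mathcal B|\,|\mathcal B'|\,d^{-1/54}\le n^{k-c_1m/(54\log m)+O(1)}.$$

For large $k$, each contribution is $n^{k-\Omega(k/\log k)}$. ∎

### 6.2 Applying the Algorithm at Other Space Bounds

A simple self-reduction now lowers the space.

**Reminder of Theorem 1.** *For $k\ge k_0$ and $\delta\in(0,1]$, $k$-SUM is in $\mathsf{TISP}(n^{k-c\delta k/\log k},n^\delta)$.*

*Proof.* Cut each list into consecutive pieces of length at most $n'=\lceil n^{\delta/C}\rceil$, and apply Theorem 11 to every $k$-tuple of pieces. The space is $O(n'^C)=O(n^\delta)$. The time is
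$$O\big((n/n')^k\,n'^{\,k-c_2k/\log k}\big)=O\big(n^{k-c\delta k/\log k}\big),\qquad\text{where }c=c_2/C.\qquad∎$$

With space $O(n^s)$ for $s>1$, the savings in [11] are about $\sqrt{2sk}$. We improve on this whenever $k/s$ exceeds a sufficiently large constant.

**Corollary 12.** *For every integer $s$ with $1\le s\le k/k_0$, $k$-SUM is in $\mathsf{TISP}(n^{k-ck/(2\log(k/s))},n^s)$.*

*Proof.* Merge the lists $s$ at a time into $k'=\lfloor k/s\rfloor$ lists of $n^s$ sums. For each choice of entries from the leftover lists, add their sum to the first merged list and apply Theorem 1 with $\delta=1$. The savings are $s\cdot ck'/\log k'\ge ck/(2\log(k/s))$. ∎

## 7 Future Work

We have not shown that linear space allows savings linear in $k$. The factor $\log k$ comes entirely from the $O(\log m)$ levels in the Partition Theorem, since Theorem 3 gives linear savings on boxes that are $n^{\Omega(m)}$-spread. Can the factor be removed, perhaps by partitioning into sets more general than boxes?

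For integers of $O(\log n)$ bits, Theorem 3 needs only polylogarithmic space. The Partition Theorem needs more, because it stores the sides of its boxes explicitly. Can worst-case $k$-SUM be solved in polylogarithmic space with savings that grow with $k$?

## A From Reals to Integers

We use simultaneous Diophantine approximation [14, Proposition 1.39]. Given rationals $\alpha_1,\dots,\alpha_N$ and $\xi\in(0,1)$, it finds in deterministic polynomial time integers $p_1,\dots,p_N,q$ with $|q\alpha_i-p_i|\le\xi$ for all $i$ and $1\le q\le2^{N(N+1)/4}\xi^{-N}$.

*Proof of Lemma 4.* Let $N=kn$, let $x\in\mathbb R^N$ be the vector of input entries, and put $Q=2^{N^2}(4k)^N$. Call $z\in\mathbb Z^N$ *short* if $\|z\|_1\le k$. We construct an integer vector that is orthogonal to exactly the same short vectors as $x$.

Subtraction of reals is simulated by keeping each number as a formal difference of two registers. Multiplication by an integer is done by repeated doubling.

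Start with $w=x$, and repeat the following round while $w\ne0$. Let $\mu=\max_i|w_i|$. By binary long division, which uses only doubling, subtraction and comparison, compute rationals $\alpha_i$ within $1/(4kQ)$ of $w_i/\mu$. Apply the approximation algorithm with $\xi=1/(4k)$. This gives $1\le q\le Q$ and $p\in\mathbb Z^N$ with
$$|qw_i/\mu-p_i|\le1/(2k)\quad\text{for all }i.$$
Record $p$, and replace $w$ by $w'=qw-\mu p$.

If $z$ is short and $z\cdot w=0$, then $|z\cdot p|\le1/2$, so $z\cdot p=0$. Hence for short $z$, we have $z\cdot w=0$ if and only if $z\cdot p=0$ and $z\cdot w'=0$.

If $w_i=0$ then $p_i=0$, and if $w_i=\pm\mu$ then $p_i=\pm q$. In both cases $w_i'=0$. So the support of $w$ shrinks in every round, and there are at most $N$ rounds.

The recorded vectors $p^{(1)},p^{(2)},\dots$ have entries of absolute value at most $Q$. Output
$$\tilde x=\sum_j(kQ+1)^j\,p^{(j)}.$$
For short $z$ we have $|z\cdot p^{(j)}|\le kQ$. Thus $z\cdot\tilde x=0$ if and only if every $z\cdot p^{(j)}$ vanishes, which holds if and only if $z\cdot x=0$.

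The entries of $\tilde x$ have $O(N^3)$ bits, and the procedure performs $N^{O(1)}$ operations. On the word-RAM, all intermediate numbers exceed the input length by only $N^{O(1)}$ bits, so the same bounds hold there. ∎
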